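\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\tilde{\mathcal O}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\tens}{\mathbin{\dot\otimes}}
\newcommand{\ta}{\tilde\alpha}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\newtheorem{theorem}{Theorem}[subsection]
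\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof.} }

\title{Annihilating ideals and nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
At every non-critical level we determine the annihilating ideal, in the universal affine vertex algebra, of every simple highest weight module. These ideals are all the prime ideals, and they are parametrized by the nilpotent orbits in one orbit closure. This classifies the simple highest weight modules over the simple affine vertex algebras. We also compute the associated varieties of the prime quotients, which proves a conjecture of Shan, Yan and Zhao and extends it to all types.
\end{abstract}

\maketitle

\section{introduction}

Let $\g$ be a simple complex Lie algebra, $V=V^k$ its universal affine vertex algebra of level $k$, and $L_k$ the simple quotient. A smooth $\hg$-module $M$ of level $k$ is a $V$-module and has an annihilating ideal $\Ann M=\{a\in V: Y(a,z)M=0\}$.

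Frenkel and Malikov \cite[Theorem 5.3.1]{FM} proved that $I\mapsto IV_\lambda^k$ identifies the ideals of $V$ with the submodules of a Weyl module $V^k_\lambda$, provided that $k$ is admissible and $\lambda$ is integral, regular and dominant. From this they obtained the annihilating ideal of the simple quotient of $V_\lambda^k$, and they asked what can be said about the ideals themselves.

Here we find the annihilating ideals with no hypothesis on the weight, at every non-critical level. Put $\kappa=k+h^\vee$. If $\kappa\notin\Q_{\ge0}$, then $V$ is simple \cite{GK}. We therefore assume that $\kappa=p/q>0$, in lowest terms.

\subsection{Primitive ideals of $U(\g)$}
The ideals of $U(\g)$ with a fixed regular infinitesimal character correspond to the submodules of a dominant Verma module \cite{J1,BG}. The prime ones are annihilators of simple highest weight modules (Duflo). Their inclusions are governed by the left Kazhdan--Lusztig order (Joseph, Vogan), and their associated varieties by the Springer correspondence \cite{BB,J2}.

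The theorem of Frenkel and Malikov is an affine form of the first statement. We prove affine forms of the others. Two features are new: only two-sided cells matter, and weights with different integral Weyl groups can have the same annihilator.

\subsection{The affine case}
Let $M(\lambda)$ and $L(\lambda)$ be the Verma module and the simple module of level $k$ with highest weight $\lambda-\rho$. Thus $L_k=L(\rho)$. Long roots have square length $2$. For a root $\alpha$ put
\[r_\alpha=2/(\alpha,\alpha),\qquad \kappa r_\alpha=\ell_\alpha/q_\alpha\ \text{ in lowest terms},\qquad \ta=\ell_\alpha\alpha ,\]
and let $r=\max r_\alpha$. The $\ta$ form a root system, with root lattice $\Lambda$. Let $G_k$ be the adjoint group with this root system and $\g_k$ its Lie algebra. Then $\g_k$ is Langlands dual to $\g$ if $q$ is prime to $r$, and is isomorphic to $\g$ otherwise. Nilpotent orbits are ordered by inclusion of closures.

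A weight $\lambda\in\h^*$ defines an element $s_\lambda$ of the torus $\Hom(\Lambda,\C^*)\subset G_k$ by
\[s_\lambda(\beta)=\exp(2\pi i(\lambda,\beta)/\kappa).\]
Let $H$ be its connected centralizer. The integral Weyl group of $\lambda$ is the affine Weyl group of $H$. Write $\lambda=w\xi$, with $\xi$ dominant for this group and $w$ as long as possible. Lusztig's bijection attaches to the two-sided cell of $w$ a nilpotent orbit $o(\lambda)$ of $H$. We put
\[\OO(\lambda)=G_k\cdot o(\lambda),\qquad \OO_k=\OO(\rho).\]

\begin{theorem}\label{main}
(i) For all $\lambda,\mu\in\h^*$,
\[\Ann L(\lambda)\subset\Ann L(\mu)\iff\OO(\lambda)\le\OO(\mu).\]
In particular, $L(\lambda)$ is an $L_k$-module if and only if $\OO(\lambda)=\OO_k$.

(ii) Every prime ideal of $V$, and in particular the annihilator of every simple smooth module, equals $\Ann L(\lambda)$ for some $\g$-integrable $L(\lambda)$.

(iii) The orbits $\OO(\lambda)$ are exactly the orbits $\OO\le\OO_k$.
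\end{theorem}

So the prime ideals are the ideals $I_\OO$, $\OO\le\OO_k$, where $I_{\OO(\lambda)}=\Ann L(\lambda)$. This determines the lattice of all ideals up to nilpotents (Corollary \ref{lattice}). An explicit description of $\OO_k$ is in Lemma \ref{bound}.

Let $\OO\subset\g_k$ be a nilpotent orbit with neutral element $h$. Define $\lambda_h\in\h^*$ by $\langle\lambda_h,\alpha^\vee\rangle=\ta(h)/2q_\alpha$. Let $d(\OO)\subset\g$ be the dense orbit in the variety of the maximal ideal of $U(\g)$ with infinitesimal character $\lambda_h$. This is the covering duality of Gao, Liu, Lo and Shahidi, see \cite{SYZ2}.

Levi subalgebras $\fl\subset\g$ and $\fl_k\subset\g_k$ correspond through $\alpha\leftrightarrow\ta$. Choose $\fl$ so that $\OO$ contains a distinguished orbit $o$ of $\fl_k$, and choose a parabolic subalgebra $\fl\oplus\fu$. With $\fz(\fl)$ the center of $\fl$ and $G$ the adjoint group of $\g$, put
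\[S(\OO)=G\cdot\bigl(\fz(\fl)+\overline{d_\fl(o)}+\fu\bigr).\]
This is the closure of a decomposition class, and it depends only on $\OO$ and $q$.

\begin{theorem}\label{variety}
The associated variety of $V/I_\OO$ is the union of the $S(\OO')$ with $\OO\le\OO'\le\OO_k$. In particular, the associated variety of $L_k$ is the irreducible variety $S(\OO_k)$.
\end{theorem}

\subsection{Earlier work}
At admissible levels, the simple highest weight $L_k$-modules and the associated variety of $L_k$ were found by Arakawa \cite{A1,A2}. At other levels they were known in special cases, for example \cite{ADFLM}.

For simply-laced $\g$, the last assertion of Theorem \ref{variety} is the conjecture of Shan, Yan and Zhao \cite{SYZ1,SYZ2}; our $\OO_k$ is their $\check\OO(p)$ by \cite[Theorem 4.2.1]{SYZ1}. For quasi-lisse integer levels they also proposed a description of simple modules by left cells \cite{SYZ3}. Adamovi\'c, Dai and Sun \cite{ADS} classified the quasi-lisse $L_k$, and found their associated varieties in rank at most six and for $E_7,E_8$. Jiang, Song and Wu \cite{JSW} found generators of the maximal ideal and announced work on associated varieties. We recall that Dhillon and Faergeman have announced results relating ideals and highest weight modules of affine vertex algebras to cells. We have not seen a written account, and there may be overlap with Theorem \ref{main}.

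The use of Kazhdan--Lusztig tensoring comes from \cite{FM}. Parts (ii) and (iii) of Theorem \ref{main} parallel the classification of thick and prime tensor ideals of tilting modules by Ostrik and by Coulembier, Etingof and Ostrik \cite{CEO}, whose nilpotence argument we borrow. Rigidity of projective modules at positive level was proved for $\mathfrak{sl}_2$ by McRae and Yang \cite{MY}. Parabolic Wakimoto modules are used to study associated varieties in \cite{ADS}.

We prove exactness of tensoring only at large level. The passage to all levels rests on Proposition \ref{key}, which needs no exactness, and on Lemma \ref{raise}.

\section{preliminaries}

\subsection{Notation}
We identify $\h$ with $\h^*$. The roots, Weyl group and weight lattice are $\Phi,W,P$, and $P^{++}$ is the set of regular dominant integral weights. Each $\ell_\alpha$ is prime to $q$. We put $W_k=W\ltimes\Lambda$.

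The category $\cO$ consists of the $\h$-semisimple modules of level $k$ on which the nilradical of the Iwahori subalgebra acts locally nilpotently. They are graded by the generalized eigenvalues of the Sugawara operator $L_0$. The $\g$-integrable ones form the subcategory $\tO$. The duality fixing the simple modules is $D$. For $\mu\in P^{++}$, $V(\mu)$ is the Weyl module with simple quotient $L(\mu)$; thus $V=V(\rho)$.

Let $\cV\subset\cO$ and $\cW\subset\tO$ consist of the modules with a finite Verma, respectively Weyl, filtration. Since $\kappa>0$, simple modules have projective covers $Q(\lambda)\in\cV$ in $\cO$ and $\tilde Q(\mu)\in\cW$ in $\tO$, and BGG reciprocity holds. Each object of $\cV$ has a finite projective resolution whose terms and kernels lie in $\cV$. Comparing conformal weights shows that $V=\tilde Q(\rho)$.

\subsection{Prime ideals}
Ideals of $V$ are its $\hg$-submodules. We write $IM$ for the span of the $a_{(n)}m$, $a\in I$, $m\in M$. Then $I(JM)=(IJ)M$ \cite[\S4.5]{LL}. A proper ideal $I$ is \emph{prime} if $JJ'\subset I$ implies $J\subset I$ or $J'\subset I$. Hence annihilators of simple modules are prime.

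\begin{lemma}\label{duflo}
The module $V$ has a filtration of length $|\Phi^+|+1$ with semisimple quotients. If $I$ is prime, then $V/I$ contains a simple submodule $L(\delta)$, $\delta\in P^{++}$, and $I=\Ann L(\delta)$.
\end{lemma}

\pf By \cite{Fi}, the block of $V$ in $\tO$ is equivalent to an integral parabolic block of an untwisted affine algebra. The finite truncations of such a block are standard Koszul \cite{SVV}, and the graded multiplicities of standard modules are antispherical Kazhdan--Lusztig polynomials \cite{Gr}. These have degree at most $|\Phi^+|$ \cite[\S4]{CEO}. So any product of $|\Phi^+|+1$ radical morphisms between indecomposable projectives acts on $V$ by zero. This gives the filtration.

Hence $V/I$ has a simple submodule $J/I$. Since $\Ann(J/I)\cdot J\subset I$ and $I$ is prime, $\Ann(J/I)=I$. \qed

\subsection{Cells}\label{cells}
Let $K$ be a connected reductive group with Weyl group $W_K$ and root lattice $\Lambda_K$. In the group algebra of its affine Weyl group $W_K\ltimes\Lambda_K$, put $C_w=\sum_yP_{y,w}(1)y$. Write $y\le_Rw$ if $C_y$ occurs in some $C_wC_x$, and define $\le_L$ and $\le_{LR}$ likewise. For an irreducible representation $E$ of $W_K$, let $\Spr(E)$ be its Springer orbit, normalized by $\Spr(\sgn)=0$. Truncated induction is denoted by $j$. We use the following facts.

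(a) Products $C_xC_y$ have non-negative coefficients in the basis $C_z$. The two-sided cell of $w$ contains $w^{-1}$ and some term of $C_{w^{-1}}C_w$ \cite{L}.

(b) There is a map $w\mapsto o(w)$ onto the nilpotent orbits of $K$ such that $y\le_{LR}w$ if and only if $o(y)\le o(w)$ \cite[IV, Theorem 4.8]{L}, \cite{Be}. Each two-sided cell contains an element $w$ that is shortest in $W_Kw$ \cite{LX}.

(c) Each simple module $S$ has an orbit $o(S)$ such that $C_wS\ne0$ for some $w$ with $o(w)=o(S)$, and only for $w$ with $o(w)\ge o(S)$. Let $t$ be a character of $\Lambda_K$, let $W_t$ be the Weyl group of its connected centralizer, and let $\sigma$ be an irreducible representation of $W_t$. Then the module induced from the $W_t\ltimes\Lambda_K$-module $\sigma\otimes t$ is semisimple, and all its constituents have orbit $K\cdot\Spr(\sigma\otimes\sgn)$.

This is Kato's classification \cite{Ka} combined with \cite[III, Theorem 3.4; IV, Theorem 4.2]{L}. Indeed, a standard module has the character of a simple module over the asymptotic ring of its cell, and all its constituents but one belong to strictly larger orbits.

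(d) Let $W_J$ be the stabilizer of a point; it is conjugate to a finite standard parabolic subgroup. Let $c$ be a two-sided cell of $W_J$, and let $E_c$ be the special representation such that $E_c\otimes\sgn$ occurs in the subquotient spanned by the $C_w$, $w\in c$. Then $o(c)=\Spr(j_{W_J}^{W_K}E_c)$ \cite[IV]{L}. In particular, the longest element of $W_J$ has orbit $\Spr(j_{W_J}^{W_K}\sgn)$.

(e) If $e$ is an even nilpotent element with neutral element $h$, and $W_h$ is the stabilizer of $h$, then $\Spr(j_{W_h}^{W_K}\sgn)$ is the orbit of $e$. This holds because that orbit is Richardson.

\subsection{Characters and a lemma on weights}
Fix a coset $\Xi=\lambda+P$. Its integral Weyl group $W_\Xi$ is generated by the reflections in the hyperplanes
\[\langle x,\alpha^\vee\rangle=c,\qquad c\in\kappa r_\alpha\Z\cap(\langle\lambda,\alpha^\vee\rangle+\Z).\]
The roots that occur form the set $\Phi_H=\{\alpha:s_\lambda(\ta)=1\}$. Taking a special vertex $\eta$ of the dominant alcove as origin, we have $W_\Xi=W_H\ltimes\Lambda_H$ and
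\begin{equation}\label{eta}
(\eta,\alpha)\in\kappa\Z,\qquad\langle\lambda-\eta,\alpha^\vee\rangle\in\Z\qquad(\alpha\in\Phi_H).
\end{equation}

Let $\C[\Xi]$ have basis $e^\nu$, $\nu\in\Xi$, and put $p_\nu=\sum_{\nu'}(Q(\nu):M(\nu'))e^{\nu'}$. The $p_\nu$ form another basis. Let $\xi$ be dominant with stabilizer $W_\xi$, and let $w$ be longest in $wW_\xi$. The character formula of Kashiwara and Tanisaki \cite{KT} says that
\begin{equation}\label{KT}
p_{w\xi}=|W_\xi|^{-1}C_we^\xi .
\end{equation}
For any $w$, the element $C_we^\xi$ is a non-negative combination of the $p_{z\xi}$ with $z\le_Rw$ and $z$ longest in $zW_\xi$.

The dual of $\C[\Xi]$ is the space of functions on $\Xi$. A module $M$ with finite multiplicities has a class $[M]$ in it, defined by $\langle[M],p_\nu\rangle=[M:L(\nu)]$. The class of $M(\nu)$ is the delta function $e^\nu$. The ring $R=\C[P]^W$ acts on both spaces and commutes with $W_\Xi$. The adjoint of $\chi\in R$ is $\chi^*$, where $(e^\beta)^*=e^{-\beta}$.

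For $A\in\cW$ define $\chi_A\in R$ by $[A]=\chi_A[V]$, and put $\pi_\mu=\chi_{\tilde Q(\mu)}$. The $\pi_\mu$ form a basis of $R$, and reciprocity gives
\begin{equation}\label{alt}
\pi_\mu[V]=\sum_{w\in W}\sgn(w)\,wp_\mu .
\end{equation}

The next lemma uses the length argument of \cite{BG}.

\begin{lemma}\label{right}
Let $\mathcal T\subset\Xi$ be such that the span of the $p_\nu$, $\nu\in\mathcal T$, is $R$-stable. Let $\xi,\xi'\in\Xi$ be dominant, and let $w,y$ be longest in $wW_\xi$, $yW_{\xi'}$. If $w\xi\in\mathcal T$ and $y\le_Rw$, then $y\xi'\in\mathcal T$.
\end{lemma}

\pf For $x$ longest in $W_\xi xW_{\xi'}$, define $W_\Xi$-maps $\C[W_\Xi\xi]\to\C[W_\Xi\xi']$ by
\[O_xe^\xi=\sum_{\nu\in W_\xi x\xi'}e^\nu,\qquad\Theta_xe^\xi=p_{x\xi'} .\]
Then $\Theta_x-O_x$ is a combination of the $O_{x'}$ with $x'<x$.

For such $x'$ we have $|x'\xi'-\xi|<|x\xi'-\xi|$. Indeed, a step $x_1<sx_1$ in the Bruhat order, with $s$ a reflection, moves $x_1\xi'$ across a wall to the side opposite to $\xi$. This increases the distance from $\xi$ unless $s$ fixes $\xi$ or $x_1\xi'$, and in that case the double coset does not change.

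We show by induction on $|x\xi'-\xi|$ that $\Theta_x$ preserves the given span. Put $\beta=x\xi'-\xi$. Multiplication by $\sum_{\beta'\in W\beta}e^{\beta'}$, followed by projection to $\C[W_\Xi\xi']$, preserves the span. This operator is the sum of the $O_{x_1}$ with $x_1\xi'-\xi\in W\beta$. By induction, the sum of the corresponding $\Theta_{x_1}$ also preserves the span. By \eqref{KT} and \ref{cells}(a), each $\Theta_{x_1}$ has a non-negative matrix in the basis $p_\nu$. So each of them preserves the span.

Finally, $C_y$ occurs in some $C_wC_x$. Multiplying $C_x$ on the two sides by the sums over $W_\xi$ and $W_{\xi'}$, we may take $x$ longest in its double coset. Then $p_{y\xi'}$ occurs in $\Theta_xp_{w\xi}$. \qed

\section{the kazhdan--lusztig tensoring}

\subsection{Definition}
Attach $M\in\cO$ to $0$, attach $A_1,\dots,A_n\in\tO$ to distinct points $z_i\in\C^*$, and attach $N\in\cO$, twisted by the Chevalley involution, to $\infty$. Let $\cH(N,A_1,\dots,A_n,M)$ be the space of coinvariants of the Lie algebra $\Gamma$ of $\g$-valued rational functions regular at all other points. Thus $\cH(N,M)^*=\Hom(M,DN)$.

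If the $A_i$ are Weyl modules and $M,N$ are Verma modules, their tensor product is induced from $\h$ to $\Gamma$. Its higher homology relative to $\h$ therefore vanishes. Hence, for $A_i\in\cW$ and $M,N\in\cV$, the functor $\cH$ is exact in each variable and
\begin{equation}\label{dim}
\dim\cH(N,A_1,\dots,A_n,M)=\langle\chi_{A_1}\cdots\chi_{A_n}[M],[N]\rangle .
\end{equation}

Since $\cO$ has enough projectives and $\cH$ commutes with colimits, there is a unique $A\tens M\in\cO$ with $\cH(N,A,M)=\cH(N,A\tens M)$, naturally in $N$; here $z_1=1$. The functor $\tens$ is right exact and commutes with direct sums.

As usual, morphisms $A\tens M\to N$ are the same as logarithmic intertwining operators, and the coefficients of the universal operator span $A\tens M$. In particular:
\begin{itemize}
\item $V\tens M=M$, and a morphism $\phi:A\to V$ induces $\phi_M:A\tens M\to M$ with image $\phi(A)M$;
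\item for $A,B\in\tO$ we have $A\tens B\in\tO$, and $A\tens B\cong B\tens A$ naturally.
\end{itemize}

If $A\in\cW$ and $M\in\cV$, exactness of $\cH$ in $N$ gives $\Ext^1(A\tens M,DM(\nu))=0$ for all $\nu$. With \eqref{dim}, this shows that $A\tens M\in\cV$ and $[A\tens M]=\chi_A[M]$. So $A\tens{?}$ is exact on $\cV$, and its higher derived functors vanish there. The same argument with $\g$ in place of $\h$ gives $A\tens B\in\cW$ and $\chi_{A\tens B}=\chi_A\chi_B$ for $A,B\in\cW$.

\subsection{Associativity}
The following construction is that of Drinfeld and Kazhdan--Lusztig \cite{KL}. The count \eqref{dim} replaces their finiteness theorems for negative level.

\begin{proposition}\label{assoc}
The functor $\tens$ makes $\cW$ a monoidal category and $\cO$ a module category over it.
\end{proposition}

\pf Let $A_i\in\cW$ and $M,N\in\cV$. As the $z_i$ vary, the coinvariants form a vector bundle, with the flat connection given by $L_{-1}$. By exactness, this connection is an iterated extension of Knizhnik--Zamolodchikov connections, so it has regular singularities. Let $\mathrm{Sol}$ be the space of flat sections of the dual bundle over the contractible region $z_1>\dots>z_n>0$.

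Let $X$ be any bracketing of $A_1\tens\cdots\tens A_n\tens M$. It determines an asymptotic zone of this region. A morphism $X\to DN$, composed with the universal intertwining operators, gives a formal flat section in that zone, involving finitely many classes of exponents and powers of logarithms. Since the singularities are regular, this section converges. We get a natural map $\Hom(X,DN)\to\mathrm{Sol}$.

This map is injective, because the coefficients of the universal operators span. Both spaces have the dimension \eqref{dim}, so it is bijective.

For $n=2$, letting $N$ run over the projectives, we obtain a natural isomorphism
\[(A_1\tens A_2)\tens M\cong A_1\tens(A_2\tens M).\]
It is the evident one if $A_1$ or $A_2$ is $V$, as one sees by inserting the vacuum.

For $n=3$, all five bracketings are identified with the same space $\mathrm{Sol}$. Two adjacent zones lie on one boundary divisor. Expanding in the variable normal to that divisor shows that their identification is the isomorphism for $n=2$, applied coefficientwise. This proves the pentagon identity.

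Right exactness extends the isomorphisms from direct sums of projectives to all $M\in\cO$, and in particular to $M\in\cW$. \qed

\subsection{Tensoring and ideals}

\begin{proposition}\label{key}
Let $I$ be an ideal of $V$.

(i) The span of the $p_\lambda$ with $IL(\lambda)\neq0$ is $R$-stable.

(ii) If $IM=0$ and $\tilde Q(\mu)\tens M\ne0$, then $IL(\mu)=0$.
\end{proposition}

\pf (i) Suppose $IL(\lambda)\ne0$. Choose $B\in\cW$ and $\phi:B\to I\subset V$ with $\phi(B)L(\lambda)\ne0$. Then $\phi_{Q(\lambda)}$ is surjective, hence split.

Let $A\in\cW$ and $X=A\tens Q(\lambda)$. The functors $A\tens{?}$ and $B\tens{?}$ commute, naturally in $B$. So $\phi_X$ is isomorphic to $A\tens\phi_{Q(\lambda)}$, and it is also a split surjection.

Let $IL(\nu)=0$, and let $F$ be the left derived functor of $B\tens{?}$. The morphism $F(L(\nu))\to L(\nu)$ induced by $\phi$ factors through the top cohomology $B\tens L(\nu)$, so it is zero. For a morphism $\gamma:X\to L(\nu)[i]$ in the derived category, naturality shows that $\gamma\circ\phi_X$ factors through the $i$-th shift of this zero morphism. As $\phi_X$ is split, $\gamma=0$.

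Thus $\Ext^i(X,L(\nu))=0$ for all $i$. The Euler characteristic of these groups is the coefficient of $p_\nu$ in $[X]=\chi_Ap_\lambda$. The $\chi_A$ span $R$, so (i) follows.

(ii) Suppose $IL(\mu)\ne0$, and choose $\phi:B\to I$ with $\phi_{\tilde Q(\mu)}$ surjective. Then $\phi_{\tilde Q(\mu)}\tens M$ is surjective. It is isomorphic to $\tilde Q(\mu)\tens\phi_M=0$, so $\tilde Q(\mu)\tens M=0$. \qed

\subsection{Rigidity at large level}
From now on, \emph{large} means that $\kappa$ exceeds a constant depending only on $\g$.

\begin{proposition}\label{rigid}
Let $\kappa$ be large. Then $\tilde Q(\mu)\tens{?}$ is exact and acts on classes by $\pi_\mu$. For a simple $M\in\cO$ and any $n\ge1$, the conditions
\[\tilde Q(\mu)\tens M=0,\qquad\pi_\mu[M]=0,\qquad\pi_\mu^*[M]=0,\qquad\pi_\mu^n[M]=0\]
are equivalent.
\end{proposition}

\pf Let $E$ be a fundamental representation of $\g$, and write $V_E$ for the induced module. For large $\kappa$, the constituents of products of at most three copies of $E$ and $E^*$ have conformal weights in $[0,1)$. Their Weyl modules are then projective in $\tO$, and they have the same morphisms as the $\g$-modules.

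On these modules $\tens$ is thus induced by $\otimes$. The associativity constraint is the Knizhnik--Zamolodchikov associator, which tends to $1$ as $\kappa\to\infty$. So the zigzag compositions formed from the evaluation and coevaluation of $E$ are non-zero scalars, and $V_E$ is rigid.

Tensoring with a rigid object has exact adjoints on both sides. Hence it is exact and preserves projectives. So products of the $V_E$ are projective in $\tO$, and comparison of highest terms shows that every $\tilde Q(\mu)$ is a summand of such a product. Thus $\tilde Q(\mu)$ is rigid.

Let $F=\tilde Q(\mu)\tens{?}$, and let $F^*$ be its adjoint. By adjunction with projectives, $F^*$ and $F$ act on classes by $\pi^*_\mu$ and $\pi_\mu$. Since $F$ is a summand of $FF^*F$, $F^*$ is a summand of $F^*FF^*$, and $R$ is commutative, the four conditions are equivalent. \qed

\section{supports of characters}

In this section $\kappa$ is large. In particular, every coset $\Xi$ contains a weight with trivial stabilizer.

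\begin{proposition}\label{large}
Let $\lambda\in\h^*$.

(i) If $\pi_\mu[L(\lambda)]\ne0$, then $\OO(\lambda)\le\OO(\mu)$.

(ii) There is $\mu\in P^{++}$ with $\pi_\mu[L(\lambda)]\ne0$ and $\OO(\mu)=\OO(\lambda)$.
\end{proposition}

\subsection{Reduction to cells}\label{red}
For a nilpotent orbit $o$ of $H$, let $\cF_o$ be the space of functions on $\Xi$ killed by all $C_w$ with $o(w)\not\ge o$. By \eqref{KT}, it consists of the possibly infinite combinations of the $[L(\nu)]$ with $o(\nu)\ge o$. It is $R$-stable. Let $T=\Hom(P,\C^*)$, and let $Z_o\subset T$ be the zero set of the annihilator of $\cF_o$ in $R$.

\begin{lemma}\label{twosided}
Let $o=o(\lambda)$. Then $\pi_\mu[L(\lambda)]=0$ if and only if $\pi_\mu\cF_o=0$, if and only if $\pi_\mu$ vanishes on $Z_o$. The same holds for $\pi_\mu^*$.
\end{lemma}

\pf Let $\mathcal T=\{\nu\in\Xi:\pi_\mu[L(\nu)]\ne0\}$. The operators $\pi_{\mu'}$ and $C_x$ commute with $\pi_\mu$. All of them, including $\pi_\mu$, have non-negative matrices in the basis of simple classes. So they preserve the span of the simple classes killed by $\pi_\mu$.

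It follows that $\mathcal T$ satisfies the hypothesis of Lemma \ref{right}, and that in a regular orbit it is closed downwards under $\le_L$. Passing to a regular orbit and back by Lemma \ref{right}, we see that $\mathcal T$ is closed downwards under $\le_{LR}$. This is the first equivalence.

If $\pi_\mu$ vanishes on $Z_o$, then a power of it kills $\cF_o$. The remaining claims now follow from Proposition \ref{rigid}. \qed

\medskip
Take $\Xi=P$, and let $\nu=w\xi$ and $\mu=y\xi'$ lie in $P^{++}$, with $w,y$ longest in their cosets. The function $[L(\nu)]$ is $W$-antiinvariant. By \eqref{alt}, $\pi_\mu^*[L(\nu)]\ne0$ if and only if $\langle[L(\nu)],\chi p_\mu\rangle\ne0$ for some $\chi\in R$. This holds for $\nu=\mu$. It also implies $w\le_Ry$, because $\chi p_\mu$ is a multiple of $C_y\chi e^{\xi'}$.

Together with Lemma \ref{twosided} and \ref{cells}(b), this proves Proposition \ref{large}(i) for $\lambda\in P$. Taking $\xi=\xi'$ regular, it also proves the following known property of the Coxeter group $W_k$, which does not depend on the size of $\kappa$:
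\begin{equation}\label{canonical}
w\le_{LR}y\ \Rightarrow\ w\le_Ry\qquad\text{if $w,y$ are shortest in $Ww,Wy$.}
\end{equation}

\subsection{The orbit of a point of $T$}
Let $\tau\in T$. Its stabilizer $W_\tau\subset W$ is generated by the reflections with $\tau(\alpha)=1$. Put $t=\tau|_\Lambda\in G_k$ and $\Phi_t=\{\alpha:\tau(\ta)=1\}$. Let $G_t$ be the connected centralizer of $t$, with Weyl group $W_t\supset W_\tau$ and root lattice $\Lambda_t$. Define
\[u(\tau)=G_k\cdot\Spr(j_{W_\tau}^{W_t}\sgn).\]

\begin{lemma}\label{support}
(i) For $\tau\in Z_o$ we have $u(\tau)\ge G_k\cdot o$.

(ii) Equality holds for some $\tau\in Z_o$.

(iii) If $\Xi=P$, then $Z_o=\{\tau:u(\tau)\ge o\}$.
\end{lemma}

\pf Let $E_\tau$ be spanned by the functions $\nu\mapsto(w\tau)(\lambda-\nu)$ on $\Xi$, for $w\in W_H$. It is the semisimple $W_\Xi$-module
\[E_\tau=\Ind_{(W_H\cap W_\tau)\ltimes\Lambda_H}^{W_\Xi}(\psi\otimes t),\qquad\psi(w)=\tau\bigl((w-1)(\lambda-\eta)\bigr).\]
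We first show that $Z_o$ is the $W$-saturation of the set of $\tau$ such that $E_\tau$ has a constituent $S$ with $o(S)\ge o$.

The space $\cF_o$ is dual to a finitely generated $R$-module, so $Z_o$ is the set of eigenvalues of $R$ on $\cF_o$. An eigenspace is finite-dimensional and consists of exponential polynomials. Take a simple submodule of it for the commuting actions of $W_\Xi$ and $\C[P]^{W_H}$. The lattices $\Lambda_H$ and $P^{W_H}$ act semisimply on this submodule, and their sum has finite index in $P$. So the polynomial factors are constant, and the submodule lies in some $E_\tau$. Now \ref{cells}(c) gives the claim.

(i) Let $S$ be a constituent of $E_\tau$, and let $W'$ be the Weyl group of $\Phi_H\cap\Phi_t$. By \ref{cells}(c), $o(S)=H\cdot\Spr(\sigma\otimes\sgn)$ for an irreducible representation $\sigma$ of $W'$ that contains the character $\psi$ of $W'\cap W_\tau$.

Write $\tau=\exp2\pi i(x,\cdot)$. For $\alpha\in\Phi_t$, some reflection of $W_t\ltimes\Lambda_t$ with root $\alpha$ fixes $px$ exactly when $\gcd(q,r_\alpha)(x,\alpha)\in\Z$. Since $\ell_\alpha(x,\alpha)\in\Z$ and $\ell_\alpha$ is prime to $q$, this means $(x,\alpha)\in\Z$. So the stabilizer $W_\tau^\sharp$ of $px$ consists of the elements $w\in W_\tau$, each followed by the translation by $p(x-wx)$.

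Let $w\in W'\cap W_\tau$. By \eqref{eta}, $q(\eta-w^{-1}\eta)\in\Lambda_t$, and $x$ is integral on $\Lambda_t$. Hence
\[s_\lambda\bigl(p(x-wx)\bigr)=\exp 2\pi iq(\lambda-\eta,x-wx)=\psi(w)^q .\]
Also by \eqref{eta}, $(w-1)(\lambda-\eta)$ is a sum of roots in $\Phi_t$. So the order of $\psi$ on $W'\cap W_\tau$ is prime to $q$. Since $\sigma$ is defined over $\Q$, it contains $\psi^{-q}$ as well.

By Mackey's formula, the $W_t\ltimes\Lambda_t$-module induced from the $W'\ltimes\Lambda_t$-module $\sigma\otimes s_\lambda$ therefore has a non-zero $W_\tau^\sharp$-invariant vector. Applying \ref{cells}(c),(d) to $G_t$ and the longest element of $W^\sharp_\tau$, we get
\[G_t\cdot\Spr(\sigma\otimes\sgn)\le\Spr(j_{W_\tau}^{W_t}\sgn).\]
Thus $G_k\cdot o(S)\le u(\tau)$.

(iii) Here $\psi=1$, and $\Ind_{W_\tau}^{W_t}1$ contains $\sgn\otimes j_{W_\tau}^{W_t}\sgn$. So $E_\tau$ has a constituent with orbit $u(\tau)$. With (i), this proves (iii).

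(ii) Let $e\in o$ have neutral element $h$ in the Cartan subalgebra of $H$. Define $x$ by $(x,\ta)=\ta(h)/2$, and let $\tau=\exp2\pi i(x,\cdot)$. Since $p$ is large, $W_\tau$ is the stabilizer of $h$. The group $W_H\cap W_\tau$ is then generated by reflections with $\tau(\alpha)=1$, so $\psi=1$.

The element $e$ is even both in $G_t$ and in $H\cap G_t$. By \ref{cells}(e), $u(\tau)=G_k\cdot e$, and $E_\tau$ has a constituent with orbit $o$. \qed

\subsection{Proof of Proposition \ref{large}}
Put $o=o(\lambda)$ and $\OO=\OO(\lambda)$. Write $Z_\OO^P$ and $\cF^P_\OO$ for the objects attached to the coset $P$. By Lemma \ref{support}(i),(iii), $Z_o\subset Z^P_\OO$. So part (i) follows from Lemma \ref{twosided} and the integral case.

For (ii), take $\tau\in Z_o$ with $u(\tau)=\OO$. By \eqref{alt}, the function
\[f=\sum_{\mu\in P^{++}}\pi_\mu^*(\tau)[L(\mu)]\]
is the antiinvariant function on $P$ with $\langle f,\chi[V]\rangle=|W|\chi^*(\tau)$ for all $\chi\in R$. So it is a non-zero eigenfunction of $R$ with eigenvalue $\tau$.

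If $\pi^*_\mu(\tau)\neq0$, then $\pi_\mu[L(\lambda)]\ne0$ by Lemma \ref{twosided}, and so $\OO(\mu)\ge\OO$. If this inequality were always strict, $f$ would lie in $\sum_{\OO'>\OO}\cF^P_{\OO'}$. Then $\tau$ would lie in some $Z^P_{\OO'}$ with $\OO'>\OO$, contrary to $u(\tau)=\OO$. \qed

\section{annihilating ideals of highest weight modules}

The level is again arbitrary.

\subsection{Translation to large level}
The next lemma is an affine version of the translation principle of Borho and Jantzen.

\begin{lemma}\label{raise}
Given $\lambda_1,\lambda_2$, there are a large level $k'$ with $G_{k'}=G_k$, weights $\lambda'_1,\lambda_2'$, and an inclusion-preserving map $I\mapsto I'$ from ideals of $V^k$ to ideals of $V^{k'}$, such that
\[\OO(\lambda_i')=\OO(\lambda_i),\qquad\Ann L(\lambda_i')=(\Ann L(\lambda_i))' .\]
\end{lemma}

\pf Write $\lambda_i=w_i\xi_i$ as before, and let $\xi_i^\Q$ be the image of $\xi_i$ under a $\Q$-linear projection $\C\to\Q$. Choose a large, sufficiently divisible integer $m$, and put
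\[k'=k+n,\qquad n=m\kappa\in\Z,\qquad\xi_i'=\xi_i+m\xi_i^\Q .\]
The affine weight changes by an integral weight of level $n>0$. This is an extremal weight of a simple integrable module $E_i$.

The integral affine roots do not change, and the values on their coroots are multiplied by $m+1$. So $\xi_i'$ is dominant with the same stabilizer as $\xi_i$, and $\lambda_i'=w_i\xi_i'$ has the same orbit as $\lambda_i$. By the translation theorem of \cite[\S3]{KT}, $L(\lambda_i')$ is a direct summand of $L(\lambda_i)\otimes E_i$.

Let $I'$ be the preimage of $I\otimes L_n$ under the diagonal map $V^{k'}\to V^k\otimes L_n$. The module $L(\lambda_i)\otimes E_i$ is simple over $V^k\otimes L_n$, with annihilator $\Ann L(\lambda_i)\otimes L_n$. By locality, the vectors killed by a given field $Y(a,z)$ form a submodule \cite[\S4.5]{LL}. So a field that kills $L(\lambda_i')$ kills all of $L(\lambda_i)\otimes E_i$. \qed

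\subsection{Proof of Theorem \ref{main}}
Part (ii) is Lemma \ref{duflo}.

Suppose that $\Ann L(\lambda)\subset\Ann L(\lambda')$. To prove $\OO(\lambda)\le\OO(\lambda')$, we may assume by Lemma \ref{raise} that $\kappa$ is large. Choose $\mu$ for $\lambda'$ as in Proposition \ref{large}(ii). By Propositions \ref{rigid} and \ref{key}(ii), $\Ann L(\lambda')\subset\Ann L(\mu)$.

Let $L(\delta)\subset V/\Ann L(\mu)$ be a simple submodule. It is a subquotient of $V/\Ann L(\lambda)$, which acts faithfully on $L(\lambda)$. Hence $\tilde Q(\delta)\tens L(\lambda)\ne0$. Also $L(\delta)$ acts non-trivially on $L(\mu)$, so $L(\delta)\tens L(\mu)\ne0$. By symmetry and right exactness, $\tilde Q(\mu)\tens L(\delta)\ne0$. Two applications of Proposition \ref{large}(i) give
\[\OO(\lambda)\le\OO(\delta)\le\OO(\mu)=\OO(\lambda').\]

Conversely, let $\OO(\lambda)\le\OO(\lambda')$ at any level. By part (ii) and what we have just proved, we may replace $\lambda,\lambda'$ by weights in $P^{++}$ with the same annihilators and orbits. Write $\lambda=w\xi$ and $\lambda'=y\xi'$. Then $w,y$ are shortest in $Ww,Wy$, so $w\le_Ry$ by \eqref{canonical}.

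Put $I=\Ann L(\lambda)$. By Proposition \ref{key}(i), Lemma \ref{right} applies to $\{\nu\in P:IL(\nu)\ne0\}$. This set does not contain $\lambda$, so it does not contain $\lambda'$. This proves (i).

Since $\Ann L_k$ is the largest proper ideal, $\OO(\lambda)\le\OO_k$ for all $\lambda$. Let $\xi$ be the dominant weight in $W_k\rho$, and let $w_\xi$ be the longest element of $W_\xi$. Every element longest in its coset is $\le_Lw_\xi$, so
\begin{equation}\label{top}
\OO_k=o(w_\xi)=\Spr(j_{W_\xi}^W\sgn).
\end{equation}

Let $o(w)\le\OO_k$. Then $C_w$ occurs in some $C_aC_{w_\xi}C_b$. By \ref{cells}(a), $C_{w^{-1}}C_aC_{w_\xi}$ has a term $C_z$ with $w\le_{LR}z\le_{LR}w^{-1}$. This $z$ is longest in $zW_\xi$, and $\OO(z\xi)=o(w)$. This proves (iii). \qed

\subsection{The lattice of ideals}
For an ideal $I$, let $U(I)$ be the union of the orbits $\OO\le\OO_k$ with $I\subset I_\OO$.

\begin{corollary}\label{lattice}
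The map $I\mapsto U(I)$ takes the ideals of $V$ onto the $G_k$-stable open subsets of $\overline{\OO_k}$. Two ideals have the same image if and only if each contains a power of the other. For every $\lambda$, we have $IM(\lambda)\ne M(\lambda)$ if and only if $\OO(\lambda)\subset U(I)$.
\end{corollary}

\pf The intersection of the primes containing $I$ kills every composition factor of $V/I$. By Lemma \ref{duflo}, its $(|\Phi^+|+1)$-st power lies in $I$. The rest is Theorem \ref{main}. \qed

\medskip
{\em Remarks.} (i) The map $I\mapsto IV(\lambda)$ can be injective only if $\OO(\lambda)=\OO_k$. At an admissible level $\OO_k$ is regular, and this condition is exactly the hypothesis on $\lambda$ in \cite{FM}. So that hypothesis is necessary. We do not classify the ideals with a given $U(I)$.

(ii) The orbit $\OO(\lambda)$ is regular exactly when $H=G_k$ and $\lambda$ is regular dominant. This recovers the classification in \cite{A2}.

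(iii) For $G_2$ at $k=-2$, the orbit $\OO_k$ is subregular. Theorem \ref{main} gives $8$ simple modules with $H=G_2$, $6$ with $H$ of type $A_1\times A_1$, and $6$ with $H$ of type $A_2$. Compare \cite{ADFLM}.

\section{associated varieties}

For a vertex algebra $\cA$ and a point $y$ of its associated variety $\operatorname{Specm}\cA/C_2(\cA)$, let $\epsilon_y:\cA\to\C$ be evaluation at $y$. Let $I_y$ be the largest ideal in $\ker\epsilon_y$. It is prime, since $\epsilon_y(a_{(-1)}b)=\epsilon_y(a)\epsilon_y(b)$.

For $\cA=V$ and $x\in\g$, write $I_x=I_{\OO_x}$. Then $x$ lies in the associated variety $X_\OO$ of $V/I_\OO$ if and only if $\OO\le\OO_x$.

We use two facts about $U(\g)$. First, suppose that an infinitesimal character has integral Weyl group $W_J$ and stabilizer $W_0$. Then the variety of its maximal ideal is the closure of
\begin{equation}\label{BV}
\Spr(j_{W_J}^WE_c),
\end{equation}
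where $c$ is the cell of $W_J$ whose subquotient contains $j_{W_0}^{W_J}\sgn$ \cite{BV,J2}. This orbit is regular if and only if $W_0=W_J$.

Second, the variety of a parabolically induced ideal is the induced variety \cite{BB}. The maximal ideal with infinitesimal character $\lambda_h$ contains the ideal induced from the corresponding maximal ideal for $\fl$. Hence $\overline{d(\OO)}\subset S(\OO)$.

\subsection{The lower bound}
Let $\OO,\fl,o$ be as in the definition of $S(\OO)$. Take $\fl$ standard, and let $h$ be the $\fl$-dominant neutral element of $o$. A weight is \emph{very general} if it avoids a suitable countable set of hyperplanes.

\begin{lemma}\label{lower}
If $|\ta(h)|<2\ell_\alpha$ for all roots $\alpha$ of $\fl$, then $\OO\le\OO_k$ and $S(\OO)\subset X_\OO$.
\end{lemma}

\pf Let $\lambda=\lambda_h+\nu$, with $\nu\in\fz(\fl)$ very general. The orbit $o$ is even, so $H$ has Lie algebra $\fl_k$. For roots $\alpha$ of $\fl$,
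\[\langle\lambda,\alpha^\vee\rangle+n\kappa r_\alpha=(\ta(h)+2n\ell_\alpha)/2q_\alpha .\]
So $\lambda$ is dominant, and its stabilizer is that of $h$ in $W_H$. By \ref{cells}(d),(e), $\OO(\lambda)=\OO$. Thus $I_\OO$ kills $L(\lambda)$.

The top component of $L(\lambda)$ is induced from a simple $\fl$-module. The annihilator of that module in $U([\fl,\fl])$ is the maximal ideal $J$ with infinitesimal character $\lambda_h$. The annihilator of an induced module depends only on the annihilator of the inducing module, and the weights $\nu$ are Zariski dense. So the image of $I_\OO$ in Zhu's algebra $U(\g)$ kills the module induced from $U(\fl)/JU(\fl)$.

That module has characteristic variety $\fz(\fl)+\overline{d_\fl(o)}+\fu$. The symbols of the image of $I_\OO$ in $U(\g)$ include the image of $I_\OO$ in $V/C_2(V)$. Hence $S(\OO)\subset X_\OO$. \qed

\subsection{Nilpotent points}
The pair $(\g_k,q)$ determines $\g$ and the numbers $q_\alpha$ in the same way as $(\g,q)$ determines $\g_k$ and these numbers. Let $d'$ be the map $d$ for $(\g_k,q)$. It takes nilpotent orbits of $\g$ to those of $\g_k$.

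\begin{lemma}\label{nilp}
If $f\in\g$ is nilpotent, then $\OO_f\le d'(f)$.
\end{lemma}

\pf We use the Drinfeld--Sokolov reduction $H_f$. It is exact on $\tO$, and $H_f(V/I)\ne0$ when $f$ lies in the associated variety of $V/I$ \cite{A1}. By Lemma \ref{duflo}, $H_f(L)\ne0$ for some composition factor $L=L(\mu)$ of $V/I_f$. We have $\OO(\mu)\ge\OO_f$.

Let $x$ be half of a neutral element of $f$. Up to a factor independent of $\nu$, the character of $H_f(V(\nu))$ is $v^{|\nu|^2/2\kappa}\chi_{V(\nu)}(v^{-x})$, where $v$ records the conformal weight (cf.\ \cite{KW}). Its lowest exponent tends to infinity with $\nu$. So exactness and local composition series give the character of $H_f(L)$ as the corresponding infinite combination.

Let $\Pi(\nu)$ be the product of the $(\nu,\alpha)$ over the positive roots with $\alpha(x)=0$, and let $W_0$ be the Weyl group of these roots. By Weyl's character formula, the character of $H_f(L)$ is a multiple of
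\[\sum_{\nu\in P}[L](\nu)\,\Pi(\nu)\,v^{|\nu-\kappa x|^2/2\kappa}.\]
Hence $\langle[L],g\rangle\ne0$ for some $g=\sum\Pi(\nu)e^\nu$, the sum being over the $\nu\in P$ on a sphere with center $\kappa x$.

The stabilizer $W_J$ of $\kappa x$ in $W_k$ preserves this sphere, and its roots are those with $\alpha(x)\in q_\alpha\Z$. Since $\Pi(\nu)=\Pi(\nu-\kappa x)$, the element $g$ generates the irreducible representation $j_{W_0}^{W_J}\sgn$. The central idempotent of this representation lies in the span of the $C_w$ with $w\le_{LR}c$, where $c$ is as in \eqref{BV}.

Therefore $g$ is a combination of the $p_\nu$ with $\OO(\nu)\le o(c)$, and so $\OO(\mu)\le o(c)$. By \ref{cells}(d) and \eqref{BV}, applied to $\g_k$, we have $o(c)=d'(f)$. \qed

\medskip
Fix $q$ and take $\kappa$ large. Then Lemma \ref{lower} applies to every orbit. So $f\in\overline{d(\OO)}$ implies $\OO\le\OO_f\le d'(f)$. Exchanging the roles of $\g$ and $\g_k$ gives the converse. Thus
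\begin{equation}\label{galois}
f\in\overline{d(\OO)}\iff\OO\le d'(f).
\end{equation}
This statement involves only $\g$ and $q$, so we may use it at every level.

\begin{lemma}\label{bound}
An orbit $\OO$ with neutral element $h$ satisfies $\OO\le\OO_k$ if and only if no $\ta(h)$ is a non-zero multiple of $2\ell_\alpha$. In that case the hypothesis of Lemma \ref{lower} holds.
\end{lemma}

\pf Apply \eqref{galois} to the Lie algebra $\g_k$ and the denominator $\max\ell_\alpha$. The number attached to the root $\ta$ is then $\ell_\alpha$, and the partner algebra has roots $\alpha^\vee$.

By \eqref{BV} and \eqref{top}, the dual of the regular orbit of the partner algebra is $\OO_k$. So $\OO\le\OO_k$ if and only if the dual of $\OO$ is regular. By \eqref{BV}, this means that no $\ta(h)/2\ell_\alpha$ is a non-zero integer.

Now consider a simple factor of $\fl_k$. The values of $h$ on its roots are even. If $\ell_\alpha$ is constant on this factor, these values together with $0$ form an unbroken string that omits $2\ell_\alpha$, and the bound follows.

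Otherwise $\ell_\alpha=p$ for short $\ta$, and $\ell_\alpha=rp$ for long $\ta$. The short roots are the non-zero weights of a representation, so the same argument bounds their values. Each long root is a sum of two short ones, which gives the remaining bound. \qed

\subsection{Reduction to a Levi subalgebra}

\begin{lemma}\label{etale}
Let $\iota:V\to\cA$ be a homomorphism to a conformal vertex algebra with $\cA/C_2(\cA)$ finitely generated. Suppose that $\operatorname{Spec}\cA/C_2(\cA)\to\g$ is unramified at a point $y$ with image $x$. Then $\iota(I_x)\subset I_y$.
\end{lemma}

\pf We use Li's decreasing filtration $F^j$ \cite{Li}. It satisfies $F^1=C_2$ and $a_{(n)}F^j\subset F^{j-n-1}$. The commutative algebra $\gr\cA$ is generated by $\gr^0\cA$ under the translation derivation.

Let $a\in\iota(I_x)$ and $\varphi=\epsilon_y\circ a_{(n)}$. Then $\varphi$ vanishes on $\iota(V)$ and on $F^j$ for large $j$. Suppose $\varphi\ne0$, and let $j$ be maximal with $\varphi(F^j)\ne0$.

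For $b\in\cA$, the commutator with $b_{(-1)}$ turns a mode of index $n$ into a sum of modes of smaller index. Moreover $\epsilon_y\circ b_{(-1)}=\epsilon_y(b)\epsilon_y$, and $\epsilon_y$ kills the images of modes of index $\le-2$. Hence $\varphi\circ(b_{(-1)}-\epsilon_y(b))^N=0$ for large $N$. So the functional induced by $\varphi$ on $\gr^j\cA$ vanishes on $\mathfrak n^N\gr^j\cA$ for large $N$, where $\mathfrak n\subset\gr^0\cA$ is the maximal ideal of $y$.

Since the map is unramified at $y$, each element of $\gr^0\cA$ is congruent to an element of $\iota(\gr^0V)$ modulo $\mathfrak n^{N+j}$. By the Leibniz rule, $\gr^jV$ maps onto $\gr^j\cA/\mathfrak n^N\gr^j\cA$. This contradicts $\varphi(\iota(V))=0$. So $\varphi=0$.

By skew-symmetry, $\epsilon_y(b_{(n)}a)=0$ for all $b$ and $n$. The elements $b_{(n)}a$ span the ideal generated by $\iota(I_x)$. \qed

\subsection{Proof of Theorem \ref{variety}}
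If $\OO\le\OO'\le\OO_k$, then $S(\OO')\subset X_{\OO'}\subset X_\OO$ by Lemmas \ref{lower} and \ref{bound}.

Conversely, let $x\in X_\OO$, with Jordan decomposition $x_s+x_n$. We may assume that the centralizer $\fm$ of $x_s$ is a standard Levi subalgebra, with simple factors $\fm_i$. Consider the parabolic Wakimoto homomorphism \cite[\S6.3]{Fr}
\[\iota:V\longrightarrow\cA=\cA_0\otimes\bigotimes_iV_i .\]
Here $\cA_0$ is the product of a $\beta\gamma$-system and the Heisenberg algebra of $\fz(\fm)$, and it is simple. The factor $V_i$ is the universal affine vertex algebra of $\fm_i$ at the level that gives the same numbers $\kappa r_\alpha$.

Let $\mathfrak p$ be a parabolic subalgebra with Levi factor $\fm$, and let $U^-$ be the opposite unipotent radical. On associated varieties, $\iota$ is the map $U^-\times\mathfrak p\to\g$, $(g,\zeta)\mapsto\operatorname{Ad}(g)\zeta$. It is \'etale at $y=(1,x)$, because $\operatorname{ad}x$ is invertible on $\g/\mathfrak p$. By Lemma \ref{etale}, $\iota(I_\OO)\subset I_y$.

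Let $x_i$ be the component of $x_n$ in $\fm_i$. The ideal $I_y$ is killed by all tensor products of functionals obtained by composing the evaluations on the factors of $\cA$ with products of modes. So it maps to zero in $\cA_0\otimes\bigotimes V_i/I_{x_i}$.

By Theorem \ref{main}, choose simple highest weight $V_i$-modules $L_i$ with annihilators $I_{x_i}$. Let $o=\prod\OO_{x_i}$, a nilpotent orbit of $\fm_k$. Tensor the $L_i$ with a Fock module of $\cA_0$ whose Heisenberg weight is very general. The result is killed by $I_\OO$ and contains a highest weight vector for $\hg$.

The integral affine roots of its weight are those of the weights of the $L_i$. So this weight has orbit $\OO'=G_k\cdot o$. By Theorem \ref{main}, $\OO\le\OO'\le\OO_k$.

Lemma \ref{nilp} and \eqref{galois}, applied to each $\fm_i$, give $x_n\in\overline{d_\fm(o)}\subset S_\fm(o)$, where $S_\fm$ is formed in $\fm$. A Levi subalgebra of $\fm_k$ in which $o$ is distinguished also serves for $\OO'$, and the center of the corresponding $\fl$ contains $x_s$. Hence $x\in S(\OO')$. \qed

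\end{document}
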